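\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,geometry,hyperref}

\newcommand{\Q}{\mathbb{Q}}
\newcommand{\G}{\mathbb{G}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\ZZ}{\mathcal{Z}}
\newcommand{\YY}{\mathcal{Y}}
\newcommand{\BB}{\mathcal{B}}
\newcommand{\J}{\mathcal{J}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\git}{\mathbin{/\mkern-6mu/}}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\sym}{Sym}
\DeclareMathOperator{\wt}{wt}
\DeclareMathOperator{\val}{val}

\newtheorem{theorem}{Theorem}[subsection]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{defn}[theorem]{Definition}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}
\numberwithin{equation}{section}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\title[A Projectivity Criterion for Artin Stacks]{A Numerical Criterion for an Artin Stack to be a Projective GIT Quotient}
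\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We extend Koll\'ar's projectivity criterion to moduli problems with strictly semistable objects, in a form which is both necessary and sufficient. A stack with the resolution property has a projective moduli space, polarised by a given line bundle, if and only if it satisfies three standard valuative conditions and one inequality for families over curves. It is then a GIT quotient. The moduli space is not assumed to exist: the proof constructs it, in any characteristic and without any local structure theory. We illustrate the criterion on compactified universal Jacobians over stacks of stable maps.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

This paper characterises the pairs $(\ZZ,L)$, consisting of an algebraic stack and a line bundle, which arise from projective Geometric Invariant Theory (GIT). The characterisation refers only to families of objects of $\ZZ$. No compactified parameter space has to be chosen, and no unstable points have to be analysed.

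When all automorphism groups are finite there is a well-established way to avoid GIT. The theorem of Keel and Mori \cite{km} provides a coarse moduli space, and Koll\'ar's criterion \cite{kollar} deduces its projectivity from the nefness of a tautological vector bundle. Melo \cite{melo} proved in this way that fine compactified universal Jacobians are projective. Both steps break down once there are strictly semistable objects. This is why Cooper \cite{cooper} returned to GIT, following Caporaso \cite{caporaso} and Pandharipande \cite{pand}, in order to treat arbitrary polarisations and ranks over stacks of stable maps.

The first step has since been extended to Artin stacks by Alper, Halpern-Leistner and Heinloth \cite{ahlh}. In characteristic zero they show that three valuative conditions are equivalent to the existence of a proper good moduli space. This space is in general only an algebraic space, and in positive characteristic their argument needs a further hypothesis on the local structure of the stack. Here we extend the second step. The resulting criterion also performs the first step, in every characteristic.

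\subsection*{Summary of Results}
Let $\ZZ$ be an algebraic stack of finite type over an algebraically closed field $k$. A \emph{generator} is a vector bundle $V$ on $\ZZ$ of rank $N\geq 2$, with trivialised determinant, whose $SL_N$-frame bundle $P$ is a quasi-affine scheme. Thus $\ZZ=[P/SL_N]$. For stacks with affine stabilisers, the existence of a generator is equivalent to the resolution property \cite{totaro, gross}. It holds for every quotient of a linearised quasi-projective scheme by a reductive group.

We say that $\ZZ$ satisfies the \emph{valuative conditions} if it is $\Theta$-reductive, S-complete and has semistable reduction; these notions are recalled in Section \ref{sec: valuative}. A \emph{filtration} of a point $z\in\ZZ(K)$ is a morphism $[\mathbb{A}^1_K/\G_m]\to\ZZ$ sending $1$ to $z$. It induces a weighted filtration of the vector space $V_z$, and so assigns to each subspace $S\subset V_z$ a total weight $\wt(S)$. Rescaling the weights by positive rational numbers gives the \emph{rational filtrations} of $z$. The trivial filtration is allowed.

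We say that a line bundle $L$ on $\ZZ$ \emph{controls} $V$ if there is a constant $c>0$ with the following property. For every morphism $f:B\to\ZZ$ from a smooth projective curve, after replacing $B$ by a finite cover, the generic point has a rational filtration $\lambda$ such that
\begin{equation}\label{eqn: control}
\deg S\ \leq\ \wt_\lambda(S)+c\deg f^*L\qquad\text{for all subbundles } S\subset f^*V.
\end{equation}
If $\ZZ$ has finite stabilisers then all filtrations are trivial, and \eqref{eqn: control} amounts to Koll\'ar's hypothesis that $V^\vee\otimes L^c$ is nef for some $c$. In general it permits $f^*V$ to be very unstable, provided that its instability is accounted for by a degeneration inside $\ZZ$.

\begin{thmx}\label{thm: A}
Let $V$ be a generator on $\ZZ$, with frame bundle $P$, and let $L$ be a line bundle on $\ZZ$. The following are equivalent.
\begin{enumerate}
\item $\ZZ$ satisfies the valuative conditions and $L$ controls $V$.
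\item $\ZZ$ has a projective adequate moduli space, and a positive power of $L$ is the pullback of an ample line bundle on it.
\item $P$ is the full semistable locus of a projective $SL_N$-scheme, for an ample linearisation which restricts to a positive power of $L$.
\end{enumerate}
\end{thmx}

In particular, (1) does not depend on the generator. The proof passes through a master space, obtained by equipping the objects of $\ZZ$ with several complete flags in $V$. This gives a second form of the criterion, which reduces the semistable case to the stable case and requires only nefness statements.

\begin{thmx}\label{thm: B}
Suppose that $\ZZ$ has a generator $V$ and satisfies the valuative conditions. Then a fibre power of the flag bundle of $V$ contains an open substack $\YY$ which is proper, has finite diagonal and surjects onto $\ZZ$. It carries a tautological line bundle $M$ such that, for any nef line bundle $L$ on $\ZZ$, the following are equivalent.
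\begin{enumerate}
\item The conditions of Theorem \ref{thm: A} hold.
\item For some integer $b>0$, the class $M+bL$ is ample on the coarse space of $\YY$.
\item For some integer $b>0$ and some rational $\epsilon>0$, all the classes $M+bL\pm\epsilon\det S_j$ are nef on $\YY$, where $S_1\subset\dots\subset S_{N-1}$ is the first tautological flag.
\end{enumerate}
\end{thmx}

\begin{remark}
We prove nothing about stacks without the resolution property, nor about the existence of non-projective moduli spaces in positive characteristic.
\end{remark}

\subsection*{Comparison with Other Work}
The closest precedent for \eqref{eqn: control} is the work of Xu and Zhuang \cite{xz} on the projectivity of K-moduli spaces. They twist a family of Fano varieties by a torus of automorphisms in order to control a Harder--Narasimhan filtration. Their argument is specific to Fano varieties in characteristic zero, and it starts from a good moduli space which is already known to exist. The necessity of \eqref{eqn: control} is a quantitative form of the inequality of Cornalba and Harris \cite{ch}.

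The existence theorem of \cite{ahlh} rests on the local structure theorem of Alper, Hall and Rydh \cite{ahr}; see \cite{ahl} for a survey. We use the valuative conditions introduced there, but neither of these theorems. The idea of multiplying by a flag variety with a generic weight, so as to obtain a proper quotient whose projectivity can be tested numerically, is due to Seshadri \cite{seshadri}. He used it for the semistable locus of a given projective variety. Our master space is also related to that of Thaddeus \cite{thaddeus}. The proof of Proposition \ref{prop: kollar} is a variant of the arguments of Koll\'ar \cite{kollar} and Viehweg \cite{viehweg}. What is new is that the valuative conditions alone produce a proper master space, that \eqref{eqn: control} makes it projective, and that its sections can be converted into invariants on $P$.

In Section \ref{sec: jacobians} we check the criterion for the stacks of \cite{cooper}, over any algebraically closed field. This is meant as an illustration, since the existence of these moduli spaces can also be deduced from \cite{langer} and \cite{ao}. In rank one, the modular compactifications of the universal Jacobian have been classified by Fava, Pagani and Viviani \cite{fpv}, and their projectivity is studied in \cite{viviani}.

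\subsection*{Outline of the Paper}
Section \ref{sec: prelim} collects the results we quote. The master space is constructed in Section \ref{sec: master} and shown to be projective in Section \ref{sec: projectivity}. In Section \ref{sec: git} we produce invariant sections, prove that the criterion is necessary, and deduce Theorems \ref{thm: A} and \ref{thm: B}. Section \ref{sec: jacobians} contains the application.

\subsection*{Remarks on the Base Field}
The characteristic of $k$ is arbitrary. Adequate moduli spaces \cite{alper} are the stack-theoretic counterpart of good quotients by reductive groups. In characteristic zero they coincide with good moduli spaces.

\subsection*{Conventions and Notation}
We put $G=SL_N$, and write $\PP(U)$ for the space of lines in $U$. Discrete valuation rings (DVRs) are $k$-algebras. The letter $B$ always denotes a smooth connected projective curve over $k$. A vector bundle on a stack is \emph{nef} if every quotient line bundle of its pullback to any such $B$ has non-negative degree. We use additive and multiplicative notation for line bundles interchangeably, and often omit pullbacks.

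\section{Preliminaries}\label{sec: prelim}

\subsection{Filtrations and Weights}
Fix a generator $V$ and a $G$-equivariant locally closed immersion $P\subset U$ into a finite-dimensional representation. Let $K\supset k$ be a field. A rational cocharacter $\lambda$ of $G_K$ gives a grading $K^N=\bigoplus_a V_a$ and a filtration $V_{\geq a}=\bigoplus_{b\geq a}V_b$. We write $\|\lambda\|$ for the largest absolute value of a weight. For a subspace $S\subset K^N$ put
\[
\wt_\lambda(S)=\sum_a a\,\dim\frac{S\cap V_{\geq a}}{S\cap V_{>a}}.
\]
This is the smallest weight of $\lambda$ which occurs in the Pl\"ucker vector of $S$. In \eqref{eqn: control} it is evaluated on the generic fibre of the subbundle.

We call $\lambda$ \emph{admissible} for $p\in P(K)$ if, after clearing denominators, $\lim_{t\to0}\lambda(t)p$ exists in $P$. The rational filtrations of the point $p$ of $\ZZ$ are exactly those given by admissible cocharacters \cite[\S1.4]{hl}.

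Taking $S=f^*V$ in \eqref{eqn: control} shows that a line bundle which controls $V$ is nef.

\subsection{The Valuative Conditions}\label{sec: valuative}
Let $R$ be a DVR with uniformiser $\pi$ and fraction field $K$. Put
\[
\Theta_R=[\mathbb{A}^1_R/\G_m],\qquad \overline{\mathrm{ST}}_R=[\spec (R[s,t]/(st-\pi))/\G_m],
\]
where $s$ and $t$ have weights $1$ and $-1$. Each has a unique closed point $0$.

\begin{defn}[\cite{hl, ahlh}]
The stack $\ZZ$ is \emph{$\Theta$-reductive} (resp.\ \emph{S-complete}) if every morphism to $\ZZ$ from $\Theta_R\setminus0$ (resp.\ $\overline{\mathrm{ST}}_R\setminus0$) extends over $0$. It has \emph{semistable reduction} if every $K$-point extends to an $R$-point after replacing $R$ by a DVR which dominates it in a finite extension of $K$.
\end{defn}

\subsection{Stacks with Finite Diagonal}\label{sec: finite}
Let $\YY$ be a proper stack over $k$ with finite diagonal. It has a proper coarse space $Y$ \cite{km}, which is an adequate moduli space \cite[Theorem 8.3.2]{alper}. It also has a finite cover by a scheme \cite[Theorem 2.7]{ehkv}.

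A positive power of any line bundle $A$ on $\YY$ descends to $Y$. Indeed, \'etale locally on $Y$ the stack has a finite flat cover by a scheme on which $A$ is trivial, and the norm of a trivialisation trivialises a power of $A$. We call $A$ \emph{ample} if the descended bundle is ample.

\begin{lemma}\label{lem: finite}
Let $A$ be an ample line bundle on $\YY$ and let $j>0$.
\begin{enumerate}
\item If $\YY'\subset\YY$ is a closed substack and $s\in H^0(\YY',A^j)$, then a positive power of $s$ extends to $\YY$.
\item If $s\in H^0(\YY,A^j)$, then any scheme which is a $G$-torsor over $\{s\neq0\}$ is affine.
\end{enumerate}
\end{lemma}

\begin{proof}
By adequacy, a power of $s$ in (1) comes from the scheme-theoretic image of $\YY'$ in $Y$. A further power extends to $Y$ by Serre vanishing. In (2), the locus $\{s\neq0\}$ is the preimage of an affine open subscheme of $Y$, so it has a finite cover by an affine scheme. The same is then true of the torsor, and Chevalley's theorem applies.
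\end{proof}

\subsection{Vector Bundles on Curves}\label{sec: curves}
Let $E$ be a vector bundle on $B$. After a Frobenius pullback its Harder--Narasimhan factors are strongly semistable \cite[Theorem 2.7]{langer}; in characteristic zero no pullback is needed. Choose a basis of the generic fibre which splits the Harder--Narasimhan filtration. Let $\eta$ be the diagonal rational cocharacter which gives each basis vector the slope of the corresponding factor. We call it a \emph{Harder--Narasimhan cocharacter}.

The bundle associated with $E$ by any representation of its structure group is then filtered by subbundles according to the weights of $\eta$. The graded piece of weight $b$ is semistable of slope $b$ \cite[Theorems 3.18 and 3.23]{rr}.

\begin{lemma}\label{lem: close}
Let $E$ have rank $N$, and let $\lambda$ be diagonal in the same basis as $\eta$. Then $\deg S\leq\wt_\lambda(S)+N\|\lambda-\eta\|$ for every subbundle $S\subset E$.
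\end{lemma}

\begin{proof}
Intersecting $S$ with the Harder--Narasimhan filtration gives $\deg S\leq\wt_\eta(S)$. The weights of $\eta$ and $\lambda$ on any Pl\"ucker coordinate differ by at most $N\|\lambda-\eta\|$.
\end{proof}

We shall find $\lambda$ by means of the following elementary estimate.

\begin{lemma}[Hoffman \cite{hoffman}]\label{lem: hoffman}
Let $\ell_1,\dots,\ell_q$ be linear forms on a subspace $\Lambda\subset\Q^N$. There is a constant $c$ such that, for every $\delta\geq0$, every $\eta\in\Lambda$ with all $\ell_i(\eta)\geq-\delta$ lies within $c\delta$, in the maximum norm, of some $\lambda\in\Lambda$ with all $\ell_i(\lambda)\geq0$.
\end{lemma}

\section{The Master Space}\label{sec: master}

Throughout this section and the next, $\ZZ=[P/G]$ satisfies the valuative conditions.

\subsection{The Choice of Weights}
The roots of $G$ and the non-zero weights of $U$ define a hyperplane arrangement in the space of diagonal rational cocharacters. Let $\Sigma$ be the resulting complete fan, and let $\mathcal{R}$ be the finite set of primitive generators of its rays.

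\begin{lemma}\label{lem: cones}
The diagonal cocharacters which are admissible for a given point $p$ form a union of closed cones of $\Sigma$.
\end{lemma}

\begin{proof}
Let $\lambda$ be admissible, and let $\lambda'$ lie in the smallest closed cone containing $\lambda$. Each weight occurring in $p$ is non-negative on $\lambda'$, and vanishes on $\lambda'$ if it vanishes on $\lambda$. Hence $p'=\lim\lambda'(t)p$ exists in the closure of $P$ in $U$, and $\lim\lambda(t)p'=\lim\lambda(t)p\in P$. As $P$ is invariant and open in its closure, $p'\in P$.
\end{proof}

Put $m=(2N^3+1)(N^2+2)$, and let $F$ be the product of $m$ copies of the variety of complete flags in $k^N$. Write its points as $\phi=(S_{ij})$, where $1\leq i\leq m$ and $\dim S_{ij}=j$, $0<j<N$. Positive integers $a_{ij}$ define a very ample line bundle and a Mumford weight
\[
M=\bigotimes_{i,j}(\det S_{ij})^{-a_{ij}},\qquad w(\phi,\lambda)=-\sum_{i,j}a_{ij}\wt_\lambda(S_{ij}).
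\]
Let $F\subset\PP(U')$ be the equivariant embedding given by $M$. If $v\in U'$ represents $\phi$, then $-w(\phi,\lambda)$ is the smallest weight of $\lambda$ occurring in $v$.

For fixed $\phi$, the function $w(\phi,\cdot)$ is linear on each closed Weyl chamber, since it depends only on the positions of the $S_{ij}$ relative to the corresponding coordinate flag. In particular it is linear on each cone of $\Sigma$.

For $\rho\in\mathcal{R}$, the tuple $(\wt_\rho(S_{ij}))_{i,j}$ takes finitely many values as $\phi$ varies. None of them is zero, because the successive differences of $\wt_\rho$ along a complete flag are the weights of $\rho$. By avoiding finitely many hyperplanes we may therefore choose the $a_{ij}$ so that
\begin{equation}\label{eqn: generic}
\max a_{ij}\leq2\min a_{ij}\qquad\text{and}\qquad w(\phi,\rho)\neq0\ \text{ for all }\phi\text{ and all }\rho\in\mathcal{R}.
\end{equation}

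\begin{lemma}\label{lem: flags}
The stable and semistable loci of $(F,M)$ agree, and their complement has codimension at least two in $F$.
\end{lemma}

\begin{proof}
The first assertion follows from \eqref{eqn: generic} and the Hilbert--Mumford criterion. Suppose that $w(\phi,\lambda)\leq0$ for some $\lambda\neq0$. Refine the filtration of $\lambda$ to a complete flag, and let $q$ be the number of flags in $\phi$ which are not opposite to it. Put $a=\min a_{ij}$.

For an opposite flag, $\wt_\lambda(S_{ij})$ is the sum of the $j$ smallest weights. Such a flag therefore contributes at least $a\|\lambda\|/N$ to $w(\phi,\lambda)$. Any flag contributes at least $-2aN^2\|\lambda\|$. Hence $m-q\leq2N^3q$, that is $q\geq N^2+2$. The tuples in which this many flags fail to be opposite to a common flag form a set of codimension at least $N^2+2-\binom N2\geq2$.
\end{proof}

We denote this common locus by $F^s$.

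\subsection{Stable Framed Objects}

\begin{defn}
A geometric point $(p,\phi)$ of $P\times F$ is \emph{stable} if $w(\phi,\lambda)>0$ for every non-zero $\lambda$ which is admissible for $p$.
\end{defn}

All points of $P\times F^s$ are stable.

\begin{lemma}\label{lem: uniform}
A point $(p,\phi)$ which is not stable has an admissible cocharacter $\lambda$, conjugate to an element of $\mathcal{R}$, with $w(\phi,\lambda)<0$. There is a constant $\gamma>0$ such that $w(\phi,\lambda)\geq\gamma\|\lambda\|$ whenever $(p,\phi)$ is stable and $\lambda$ is admissible for $p$.
\end{lemma}

\begin{proof}
After translating by $G$ we may assume that a given admissible $\lambda\neq0$ is diagonal. By Lemma \ref{lem: cones}, $\lambda=\sum t_\rho\rho$ with $t_\rho>0$, where the $\rho\in\mathcal{R}$ which occur are admissible and lie in one cone. Then $w(\phi,\lambda)=\sum t_\rho w(\phi,\rho)$, and each $w(\phi,\rho)$ is a non-zero integer. Both assertions follow, with $\gamma^{-1}=\max_{\rho\in\mathcal{R}}\|\rho\|$.
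\end{proof}

\begin{lemma}
The stable points form an open subset of $P\times F$.
\end{lemma}

\begin{proof}
By Lemma \ref{lem: uniform}, the non-stable points are the $G$-translates of finitely many locally closed sets. They thus form a constructible set, and it suffices to show that this set is closed under specialisation.

Let $(p,\phi)$ be a point over a DVR $R$ whose generic fibre is not stable. After a finite extension, the generic fibre has a filtration with $w<0$. By $\Theta$-reductivity it extends to a morphism $\Theta_R\to\ZZ$. This gives a filtration of $R^N$ by direct summands $V_{\geq a}$, whose special fibre comes from an admissible cocharacter. The dimensions of the spaces $S_{ij}\cap V_{\geq a}$ can only increase under specialisation. So the same is true of $\wt(S_{ij})$, and $w<0$ on the special fibre.
\end{proof}

The \emph{master space} is the open substack $\YY\subset[(P\times F)/G]$ of stable points. It surjects onto $\ZZ$, since it contains $[(P\times F^s)/G]$.

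\subsection{Properness}
For a vector $v$ over a valued field we write $\val(v)$ for the least valuation of its coordinates. A bar denotes reduction to the residue field.

\begin{prop}
The diagonal of $\YY$ is finite.
\end{prop}

\begin{proof}
The diagonal is affine, so we must show that it is proper. Let $(p_1,\phi_1)$ and $(p_2,\phi_2)$ be stable points over a DVR $R$, and let $g\in G(K)$ carry the first to the second. By the Cartan decomposition we may translate the points by $G(R)$ and assume that $g=\lambda(\pi)$ for a diagonal integral cocharacter $\lambda$. We must show that $\lambda=0$.

Write $p_1=\sum u_b$ according to the weights of $\lambda$. All $u_b$ and all $\pi^bu_b$ are integral. The formula
\[
(s,t)\longmapsto\sum_{b\geq0}s^bu_b+\sum_{b<0}t^{-b}\pi^bu_b
\]
therefore defines a morphism $\overline{\mathrm{ST}}_R\to[U/G]$. It equals $\lambda(s)p_1$ where $s\neq0$ and $\lambda(t)^{-1}p_2$ where $t\neq0$, so it maps the complement of $0$ to $\ZZ$. By S-completeness this restriction extends to a morphism $\overline{\mathrm{ST}}_R\to\ZZ$. Extensions to $[U/G]$ are unique, because $[U/G]$ has affine diagonal and $0$ has codimension two in a regular stack. It follows that $\bar u_0\in P$. Thus $\lambda$ is admissible for $\bar p_1$ and $-\lambda$ is admissible for $\bar p_2$.

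Represent $\phi_i$ by a vector $v_i$ with $\val(v_i)=0$, normalised so that $\lambda(\pi)v_1=\pi^\nu v_2$. The vector $v_1$ has a component of weight $-w(\bar\phi_1,\lambda)$ and valuation zero, so $\nu\leq-w(\bar\phi_1,\lambda)$. By symmetry, $-\nu\leq-w(\bar\phi_2,-\lambda)$. Hence
\[
w(\bar\phi_1,\lambda)+w(\bar\phi_2,-\lambda)\leq0,
\]
and stability forces $\lambda=0$.
\end{proof}

\begin{prop}
The stack $\YY$ is proper.
\end{prop}

\begin{proof}
As $\YY$ is separated and of finite type, it suffices to check the existence part of the valuative criterion for complete DVRs whose generic point maps to the dense open substack $[(P\times F^s)/G]$. So let $p\in P(K)$ and $\phi\in F^s(K)$, with $\phi$ represented by $v$. Let $\OO$ be the valuation ring of $\overline K$, and put
\[
\Omega=\{g\in G(\overline K):gp\in P(\OO)\}.
\]
This set is non-empty by semistable reduction.

We claim that $\val(gv)$ attains its maximum on $\Omega$. Since $\phi$ is GIT stable, the orbit map $g\mapsto gv$ is finite. So a lower bound on $\val(gv)$ implies a lower bound on $\val(g)$, and we may restrict to the subset of $\Omega$ where $\val(g)\geq-r$, for a suitable integer $r$. Let $h_1,\dots,h_q\in k[U]$ cut out the complement of $P$ in its closure. The subset in question consists of the $\overline K$-points of the finitely many affinoids
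\[
\{g:\ \val(g)\geq-r,\ \ \val(gp)\geq0,\ \ \val(h_i(gp))=0\}.
\]
The coordinates $f_l$ of $gv$ have no common zero. So each affinoid is covered by the rational subdomains on which a given $f_l$ has least valuation. The maximum modulus principle \cite[6.2.1, Proposition 4]{bgr}, applied to $1/f_l$ on these subdomains, proves the claim.

After a finite extension of $K$ and a translation, we may assume that the maximum is attained at $g=1$, and that $\val(v)=0$. Suppose that $(\bar p,\bar\phi)$ is not stable. By Lemma \ref{lem: uniform}, after translating by $G(\OO)$, some $\rho\in\mathcal{R}$ is admissible for $\bar p$ and has $w(\bar\phi,\rho)<0$. Write $p=\sum u_b$ according to the weights of $\rho$. Then $\val(u_b)>0$ for $b<0$, and $\bar u_0\in P$.

For small rational $\epsilon>0$, put $g=\rho(\pi^\epsilon)$. The vector $gp$ is integral with reduction $\bar u_0$, so $g\in\Omega$. On the other hand
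\[
\val(gv)=-\epsilon\,w(\bar\phi,\rho)>0.
\]
This contradicts maximality. Hence $(\bar p,\bar\phi)$ is stable, as required.
\end{proof}

\section{Projectivity of the Master Space}\label{sec: projectivity}

\subsection{Nefness}
On the master space, the filtration in \eqref{eqn: control} is itself bounded by the degree of a line bundle.

\begin{prop}\label{prop: nef}
If $L$ controls $V$, then there are positive integers $b$ and $C$ such that $A=M+bL$ and $V^\vee\otimes A^C$ are nef on $\YY$.
\end{prop}

\begin{proof}
Choose $b\geq c(\gamma+\sum a_{ij})$ and $C\geq\gamma^{-1}$. Let $B\to\YY$ be a morphism, and let $S\subset V|_B$ be a line subbundle. It suffices to show that $\deg A\geq0$ and $\deg S\leq C\deg A$. These inequalities are unaffected by finite covers of $B$, so we may assume that a filtration $\lambda$ as in \eqref{eqn: control} exists.

Applying \eqref{eqn: control} to the tautological subbundles gives
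\[
\deg M=-\sum a_{ij}\deg S_{ij}\ \geq\ w(\phi,\lambda)-c\Big(\sum a_{ij}\Big)\deg L,
\]
where $\phi$ is the tuple of flags at the generic point. Since $\deg L\geq0$, Lemma \ref{lem: uniform} yields
\[
\deg A\ \geq\ \gamma\big(\|\lambda\|+c\deg L\big)\ \geq\ 0.
\]
Applying \eqref{eqn: control} to $S$ gives $\deg S\leq\|\lambda\|+c\deg L\leq C\deg A$.
\end{proof}

\subsection{Ampleness}

\begin{prop}\label{prop: kollar}
Let $L$ be nef, let $b>0$, and put $A=M+bL$. If $A$ and $V^\vee\otimes A^C$ are nef on $\YY$ for some integer $C>0$, then $A$ is ample.
\end{prop}

\begin{proof}
By the Nakai--Moishezon criterion for proper algebraic spaces \cite[Theorem 3.11]{kollar}, it suffices to show that $A$ is big on every integral closed subspace of $Y$ of positive dimension. By Section \ref{sec: finite} and Chow's lemma, such a subspace has a generically finite cover by a normal projective variety $W$ which maps to $\YY$. We show that $A$ is big on $W$.

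Let $q:W'\to W$ be the $G$-frame bundle of $V|_W$. The induced morphism $\Phi:W'\to U\times F$ is generically finite onto its image. Let $H\subset W$ be a reduced very ample divisor. Then $\dim\Phi(q^{-1}H)<\dim\Phi(W')$. Since $M$ is ample on $U\times F$, a section of some $M^t$, with $t>0$, vanishes on $\Phi(q^{-1}H)$ but not on $\Phi(W')$. Its pullback is a non-zero homomorphism
\[
\OO_W(H)\otimes M^{-t}\longrightarrow q_*\OO_{W'}.
\]
For some $j$, its image lies in the vector bundle $\E$ of functions on $W'$ which are polynomials of degree at most $j$ in the frame. This bundle is associated with a representation of $G$, so $\det\E$ is trivial. It is a quotient of $\sym^j(\OO\oplus(V^\vee)^{\oplus N})$. Since direct sums, symmetric powers and quotients of nef bundles are nef, $\E\otimes A^{Cj}$ is nef.

After blowing up $W$, the image is contained in a line subbundle $D\subset\E$. Then $D-H+tM$ is effective. If $e$ is the rank of $\E$, the determinant of the nef bundle $(\E/D)\otimes A^{Cj}$ is $Cj(e-1)A-D$. Now
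\[
\big(Cj(e-1)+t\big)A=\big(Cj(e-1)A-D\big)+(D-H+tM)+tbL+H.
\]
The four terms on the right are respectively nef, effective, nef and big. Hence $A$ is big.
\end{proof}

\section{The GIT Construction of the Moduli Space}\label{sec: git}

\subsection{Invariant Sections}

\begin{prop}\label{prop: invariants}
Suppose that $\ZZ$ satisfies the valuative conditions, that $L$ is nef, and that $A=M+bL$ is ample on $\YY$ for some $b>0$. Then condition (2) of Theorem \ref{thm: A} holds.
\end{prop}

\begin{proof}
Since $F^s\neq\emptyset$, there is a non-zero invariant $\theta\in H^0(F,M^j)^G$ with $j>0$. We are free to replace it by a power.

\emph{Invariant sections have no common zero.} Let $O\subset P$ be a closed orbit, and let $p\in O(k)$. The restriction of $L$ to $[O/G]=BG_p$ is a character $\chi$ of the stabiliser. A one-parameter subgroup $\lambda$ of $G_p$ and a line bundle of degree $\pm1$ on $\PP^1$ define a morphism $\PP^1\to BG_p$ of $L$-degree $\pm\langle\chi,\lambda\rangle$. As $L$ is nef, $\chi$ is trivial on all subtori of $G_p$, and hence has finite order. So we may assume that $L^{bj}|_O$ has an invariant trivialisation $e$.

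The product $e\otimes\theta$ is a section of $A^j$ on the closed substack of $\YY$ lying over $[O/G]$. By Lemma \ref{lem: finite}(1), some power $e^d\otimes\theta^d$ extends to $\YY$. Restrict this extension to $P\times F^s$. By Lemma \ref{lem: flags}, sections of $M^{jd}$ on $F^s$ extend uniquely to $F$, so we obtain an element
\[
\sigma\in\big(H^0(P,L^{bjd})\otimes H^0(F,M^{jd})\big)^G
\]
whose value at $p$ is $e(p)^d\otimes\theta^d$.

The vector $\theta^d$ is non-zero and fixed by $G$. By geometric reductivity \cite{haboush}, some $G$-invariant homogeneous polynomial $h$ of positive degree on $H^0(F,M^{jd})$ has $h(\theta^d)\neq0$. Then $h(\sigma)$ is an invariant section of a positive power of $L$ which does not vanish on $O$. Every orbit closure in $P$ contains a closed orbit, so such sections have no common zero.

\emph{Their non-vanishing loci are affine.} Let $s\in H^0(P,L^i)^G$ with $i>0$. By Lemma \ref{lem: flags}, the non-vanishing locus $F_\theta$ is contained in $F^s$. The section $s^{bj}\theta^i$ of $A^{ij}$ on $\YY$ therefore has non-vanishing locus $[(P_s\times F_\theta)/G]$. By Lemma \ref{lem: finite}(2), $P_s\times F_\theta$ is affine. Hence so is $P_s$, which is isomorphic to a closed subscheme of it.

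Thus every point of $P$ is $L$-semistable in Mumford's sense. By \cite[Theorem 1.10 and Appendix 1C]{mfk} there is a quasi-projective good quotient $Z=P\git G$, and a power of $L$ descends to an ample line bundle on it. It is an adequate moduli space of $\ZZ$ \cite[Theorem 9.1.4]{alper}. Semistable reduction shows that $Z$ is proper, hence projective.
\end{proof}

\subsection{Necessity of the Criterion}

\begin{lemma}\label{lem: 2 to 3}
In Theorem \ref{thm: A}, condition (2) implies condition (3).
\end{lemma}

\begin{proof}
The morphism from $P$ to the moduli space $Z$ is affine \cite[Theorem 4.3.1]{alper}. So $P$ is covered by finitely many affine sets $P_{s_i}$, with $s_i\in H^0(P,L^j)^G$. After replacing the $s_i$ by powers, we may choose a finite-dimensional $G$-stable subspace of $H^0(P,L^j)$ which contains them, and whose ratios with $s_i$ generate $k[P_{s_i}]$ for each $i$.

This subspace embeds $P$ equivariantly in a projective space. Let $\overline P$ be the scheme-theoretic closure. Then $P=\bigcup\overline P_{s_i}$ is the preimage in $\overline P{}^{ss}$ of a dense open subscheme of $\overline P\git G$ which is isomorphic to $Z$. Since $Z$ is proper, this subscheme is all of $\overline P\git G$.
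\end{proof}

\begin{prop}\label{prop: necessity}
In Theorem \ref{thm: A}, condition (3) implies condition (1).
\end{prop}

\begin{proof}
Let $P=\overline P{}^{ss}$, with $\overline P\subset\PP(U'')$ and $\OO(1)|_P=L^j$. Semistable reduction holds by \cite[Theorem 4.1]{seshadri}. A morphism from $\Theta_R\setminus0$ or $\overline{\mathrm{ST}}_R\setminus0$ to the separated scheme $\overline P\git G$ factors through $\spec R$. So any morphism from one of these stacks to $\ZZ$ lands in $[P_s/G]$ for some affine $P_s$. The $SL_N$-torsor extends over the regular codimension two point $0$, and the equivariant map to $P_s$ then extends by Hartogs' lemma. Thus the valuative conditions hold.

Let $f:B\to\ZZ$ be a morphism. Pass to a Frobenius cover as in Section \ref{sec: curves}, and trivialise the generic fibre of $f^*V$ so that a Harder--Narasimhan cocharacter $\eta$ is diagonal. The generic point becomes a point of $P(k(B))$, represented by a vector $u$. Let $\Xi$ be the set of weights of the diagonal torus which occur in $u$, and put $\beta=\min_{\xi\in\Xi}\langle\xi,\eta\rangle$.

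The vector $u$ spans the generic fibre of the subbundle $f^*L^{-j}$ of the bundle associated with $U''$. This subbundle lies in the step of weight $\beta$ of the filtration, and maps non-trivially to the corresponding graded piece. That piece is semistable of slope $\beta$, so
\[
\langle\xi,\eta\rangle\ \geq\ \beta\ \geq\ -j\deg f^*L\qquad\text{for all }\xi\in\Xi.
\]
Here $\deg f^*L\geq0$, since $L$ is semiample. There are only finitely many possibilities for $\Xi$. So Lemma \ref{lem: hoffman} gives a constant $c'$, independent of $f$, and a diagonal rational cocharacter $\lambda$ with
\[
\|\lambda-\eta\|\leq c'\deg f^*L\qquad\text{and}\qquad\langle\xi,\lambda\rangle\geq0\ \text{ for all }\xi\in\Xi.
\]
The limit of $\lambda(t)u$ exists in $U''$, and all invariant polynomials take the same values on it as on $u$. It is therefore non-zero and represents a point of $\overline P{}^{ss}=P$. Hence $\lambda$ is admissible, and \eqref{eqn: control} follows from Lemma \ref{lem: close}.
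\end{proof}

\subsection{Proofs of the Main Theorems}

\begin{proof}[Proof of Theorem \ref{thm: A}]
Propositions \ref{prop: nef}, \ref{prop: kollar} and \ref{prop: invariants} show that (1) implies (2). Lemma \ref{lem: 2 to 3} and Proposition \ref{prop: necessity} complete the cycle.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm: B}]
The pair $(\YY,M)$ was constructed in Section \ref{sec: master}. Propositions \ref{prop: nef} and \ref{prop: kollar} show that (1) implies (2), and Proposition \ref{prop: invariants} gives the converse. Since ampleness is an open condition, (2) implies (3).

Assume (3). Then $A=M+bL$ is nef. On any curve, $V$ is an iterated extension of the line bundles $S_j/S_{j-1}$, where $S_0=0$ and $S_N=V$. Each of these has degree at most $2\epsilon^{-1}\deg A$. So $V^\vee\otimes A^C$ is nef for $C\geq2\epsilon^{-1}$, and Proposition \ref{prop: kollar} gives (2).
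\end{proof}

\section{Compactified Universal Jacobians over Stable Maps}\label{sec: jacobians}

\subsection{Setup}
Let $\BB=\overline{\mathcal M}_{g,n}(X,\beta)$ be a stack of stable maps to a projective variety over $k$. It is proper with finite diagonal, has a projective coarse space, and is the quotient of a linearised quasi-projective scheme by a projective linear group \cite{ao}. Fix a generator $V_0$ and an ample line bundle $A_0$ on $\BB$.

Let $\OO(1)$ be a relatively very ample line bundle on the universal curve $\varpi$. Let $\J$ be the stack over $\BB$ of torsion-free sheaves $E$ of uniform rank $r$ and degree $d$ which are semistable with respect to $\OO(1)$. The stacks of \cite{cooper} are the $\G_m$-rigidifications of these, and have the same moduli spaces. The stack $\J$ satisfies the valuative conditions. Relative to $\BB$, this is Langton's theorem together with \cite[\S7]{ahlh} and \cite{hlhj}. The conditions hold for $\BB$ itself because it is proper with finite diagonal.

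For $m_2\gg m_1\gg0$ put
\[
V_i=\varpi_*E(m_i),\qquad H=\varpi_*\OO(m_2-m_1),\qquad \Theta=(\det V_2)^{d_1}\otimes(\det V_1)^{-d_2},
\]
where $d_i$ is the rank of $V_i$. We use the following results of \'Alvarez-C\'onsul and King \cite[\S\S4, 5 and 6.5]{ack}, which are valid in any characteristic.
\begin{enumerate}
\item[(a)] Sending $E$ to the Kronecker module $V_1\otimes H\to V_2$ is a locally closed immersion of $\J$ into the stack of such modules over $\BB$.
\item[(b)] Every submodule $(V_1',V_2')$ of the module of a semistable sheaf has $d_1\dim V_2'\geq d_2\dim V_1'$. A filtration in which equality always holds comes from a filtration of the sheaf whose associated graded sheaf is semistable.
\end{enumerate}
Let $V$ be the direct sum of $V_0\oplus V_1\oplus V_2$ and the inverse of its determinant. It is a generator on $\J$, by (a) and because the quotient of $SL_N$ by a reductive subgroup is affine.

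\subsection{Verifying the Criterion}

\begin{prop}
For $b\gg0$, the line bundle $\Theta+bA_0$ controls $V$. Hence, in any characteristic, $\J$ is the semistable stack of a projective GIT quotient, and $\Theta+bA_0$ is ample on its moduli space.
\end{prop}

\begin{proof}
Let $B\to\J$ be a morphism, and put $h=\deg A_0\geq0$. Below, the constants $c_i$ are independent of this morphism. After a Frobenius cover, choose Harder--Narasimhan cocharacters $\eta=(\eta_0,\eta_1,\eta_2)$ for the three bundles $V_i$. They determine one for $V$.

Since $\BB$ has a finite cover by a projective scheme on which $A_0$ is ample, all slopes of $V_0$ and $H$ on $B$ have absolute value at most $c_1h$. Let $\Xi$ be the set of pairs $(i,j)$ such that the product of the $i$th basis vector of $V_1$ with $H$ involves the $j$th basis vector of $V_2$. By Section \ref{sec: curves}, multiplication by $H$ sends the part of $V_1$ with slopes at least $a$ into the part of $V_2$ with slopes at least $a-c_1h$. Hence
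\[
\|\eta_0\|\leq c_1h,\qquad\eta_{2,j}-\eta_{1,i}\geq-c_1h\quad\text{for }(i,j)\in\Xi.
\]
Consider the cone and the linear form
\[
\Gamma=\{\lambda:\lambda_0=0,\ \lambda_{2,j}\geq\lambda_{1,i}\text{ for }(i,j)\in\Xi\},\qquad
\tau(\lambda)=d_1\sum_j\lambda_{2,j}-d_2\sum_i\lambda_{1,i}.
\]
Then $\tau(\eta)=\deg\Theta$. The elements of $\Gamma$ define filtrations of the generic Kronecker module by submodules. By (b) and summation by parts, $\tau\geq0$ on $\Gamma$, and every $\lambda\in\Gamma$ with $\tau(\lambda)=0$ is a rational filtration in $\J$.

There are finitely many possibilities for $\Xi$. Lemma \ref{lem: hoffman}, applied to $\Gamma$, gives $\deg\Theta\geq-c_2h$. Applied to $\Gamma\cap\{\tau\leq0\}$, it gives a rational filtration $\lambda$ in $\J$ with
\[
\|\lambda-\eta\|\leq c_3\max(h,\deg\Theta).
\]
If $b\geq c_2+1$, then both $h$ and $\deg\Theta$ are at most $\deg(\Theta+bA_0)$. Lemma \ref{lem: close} now gives \eqref{eqn: control}, and Theorem \ref{thm: A} applies.
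\end{proof}

\end{document}
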